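\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Op}{O_{\prec}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{The Rate of Adaptation in a Large Sexual Population}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a population of $N$ haploid individuals, each of which acquires new beneficial mutations at rate $\mu$. Individuals compete in pairs, so that nobody has more than $1+s$ times the average expected number of offspring, where $0<s<1$. Without recombination, the rate at which mutations accumulate is bounded uniformly in $N$. We show that with sexual reproduction and free recombination, this rate is asymptotic to a constant times $\sqrt{N\mu}$ as $N\to\infty$, and we identify the constant. In this regime, the number of selective sweeps in progress at any time is at least of order $N$, and the sweeps interfere strongly with one another.
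\end{abstract}

{\small MSC: Primary 92D15; Secondary 60J10, 60K35, 92D25}

\section{Introduction}

How quickly can a population incorporate beneficial mutations, and how much does sex help? Fisher \cite{fisher} and Muller \cite{muller} argued that a large asexual population wastes most of its beneficial mutations, because they arise in different individuals and compete, whereas a sexual population can bring them together. Haldane \cite{haldane} argued that adaptation must be slow in either case, because the fittest individuals can have only slightly more offspring than the others. We settle these questions for the following model.

The population has $N$ individuals in each generation $t=0,1,2,\dots$. An individual is a finite set of mutations, and all of these sets are empty at time zero. Let $f_i(t)$ be the number of mutations carried by individual $i$, and let $\bar f(t)$ be the average of these numbers. Fix $s\in(0,1)$ and $\mu>0$, and give individual $i$ the weight
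\begin{equation}\label{weights}
w_i(t)=1+\frac sN\sum_{j=1}^N \operatorname{sgn}\big(f_i(t)-f_j(t)\big).
\end{equation}
The members of generation $t+1$ are produced independently. Each one chooses two parents independently, picking individual $i$ with probability $w_i(t)/N$. It inherits every mutation carried by both parents, and it inherits each mutation carried by exactly one parent independently with probability $1/2$. It then acquires a Poisson$(\mu)$ number of mutations that have never been seen before.

The rule \eqref{weights} describes competition in pairs. With probability $s$, a parent is the fitter of two randomly chosen individuals, with ties broken at random, and otherwise it is chosen uniformly. If only two types are present and the fitter has frequency $p$, then its expected frequency in the next generation is $p+sp(1-p)$. To first order in $s$, this agrees with the selection in the model of Udomchatpitak and Schweinsberg \cite{us24}. They showed that when mutations are rare enough, selective sweeps occur one at a time, at a rate proportional to $N\mu s$. We are interested in the opposite case, in which $\mu$ is fixed and $N\to\infty$.

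Suppose first that there is no recombination, so that each offspring copies a single parent. Because $w_i\le 1+s$, the expectation of $N^{-1}\sum_i e^{f_i(t)}$ is multiplied by at most $(1+s)e^{\mu(e-1)}$ in each generation. Jensen's inequality then gives
\begin{equation}\label{asexual}
E[\bar f(t)]\le (s+2\mu)t\qquad\mbox{for all $N$ and $t$.}
\end{equation}

To see what to expect with recombination, let $p_v(t)$ be the frequency of the mutation $v$, and let
\[
h(t)=\sum_v p_v(t)(1-p_v(t)),\qquad \sigma(t)=\sqrt{h(t)/2}.
\]
Two parents typically differ by about $2h$ mutations, so their offspring deviates from their average by about $\sigma G$, where $G$ is standard normal. The mean should therefore increase by some multiple $\gamma\sigma$ in each generation. A single mutation barely changes the rank of its carrier, and its selective advantage is only $\gamma\sigma/h=\gamma/(2\sigma)$. If $\beta$ is the factor by which selection increases genetic drift, then the mutation fixes with probability about $\gamma/(\beta\sigma)$. Equating $\gamma\sigma$ with $N\mu\gamma/(\beta\sigma)$ suggests that $\sigma^2\approx N\mu/\beta$.

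We now define $\gamma$ and $\beta$. Let $w(y)=1+s(2y-1)$ for $0\le y\le1$. Given a distribution with quantile function $Q$, write $Z^w=Q(U)$, where $U$ has density $w$. Let $\nu$ be the unique distribution with mean zero and finite variance such that, for independent $Z_1^w$, $Z_2^w$ and $G$,
\begin{equation}\label{fixed}
\frac{Z_1^w+Z_2^w}{2}+G-\gamma\quad\mbox{has distribution }\nu,\qquad\mbox{where }\gamma=E[Z^w].
\end{equation}
Let $F$ be the distribution function of $\nu$. Let $\rho$ be the unique continuous function in $L^2(\nu)$ such that
\begin{equation}\label{rho}
\rho(z)=w(F(z))\,E\Big[\rho\Big(\frac{z+Z^w}{2}+G-\gamma\Big)\Big],\qquad \int\rho\,d\nu=1,
\end{equation}
and let $\beta=\int\rho^2\,d\nu$. We show in Section \ref{limit} that $\nu$ and $\rho$ are well defined. The constants $\gamma$ and $\beta$ are positive and depend only on $s$. Our main result is the following.

\begin{theorem}\label{mainth}
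Fix $s\in(0,1)$ and $\mu>0$. There is a constant $c>0$ such that for all $\eta>0$ and $A>1$, the following holds with probability tending to one as $N\to\infty$. For all integers $t$ such that $N^{1/2+\eta}\le t\le N^A$, we have
\begin{equation}\label{speed}
\bigg|\frac{\bar f(t+1)-\bar f(t)}{\sqrt{N\mu}}-\frac{\gamma}{\sqrt\beta}\bigg|\le N^{-c}
\end{equation}
and
\begin{equation}\label{het}
\bigg|\frac{h(t)}{N\mu}-\frac2\beta\bigg|\le N^{-c}.
\end{equation}
\end{theorem}

The result \eqref{speed} gives the rate of adaptation in every single generation after a short initial period. The result \eqref{het} says that the genetic variation is of order $N$, so the number of mutations at intermediate frequencies is of order $N$ as well. One can think of $\nu$ as the shape of the fitness distribution, and of $\rho(z)$ as the long-term genetic contribution of an individual at position $z$ in this distribution.

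\begin{corollary}\label{maincor}
If $N^{1/2+\eta}\le t_N\le N^A$ for some $\eta>0$ and $A>1$, then as $N\to\infty$,
\[
\frac{\bar f(t_N)}{t_N\sqrt{N\mu}}\to_p\frac{\gamma}{\sqrt\beta}.
\]
Furthermore, $\gamma/\sqrt\beta\sim s\sqrt{2/\pi}$ as $s\to0$.
\end{corollary}

Comparing Corollary \ref{maincor} with \eqref{asexual}, we see that sex speeds up adaptation by a factor of order at least $\sqrt N$. This is a quantitative form of the Fisher--Muller hypothesis. It also shows that a bound on the reproductive excess, however small, puts no bound on the rate of adaptation of a sexual population. On the other hand, even free recombination is far from removing interference, because mutations that spread independently would accumulate at a rate of order $N$.

For asexual populations there is an extensive rigorous theory of the rate of adaptation; see, for example, \cite{dm11, hgstw, k13, sch17, yec10}. Much less has been proved with recombination. The papers \cite{bp18, cey12, u19} treat two loci, and \cite{lm15} treats infinite populations. There are also precise results for search algorithms in which the loci are resampled independently in every generation \cite{sw19}, which removes the correlations between loci that cause most of the difficulty here. Barton, Etheridge, and V\'eber \cite{bev17} justified the normal approximation that underlies \eqref{fixed}, on time scales over which selection hardly changes the individual allele frequencies. We need to follow the population for long enough that these frequencies go from $1/N$ to $1$. To our knowledge, no previous paper has rigorously determined the rate of adaptation of a finite two-parent population with an unbounded number of interfering sweeps.

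The heuristic ideas are classical. Sved \cite{sved} and Maynard Smith \cite{ms68} pointed out that selection by rank escapes Haldane's bound, and MacKay \cite{mackay} gave a heuristic comparison of sexual and asexual populations under such selection. The order of magnitude $\sqrt{N\mu}$ can be read off from the approximations of Hill \cite{hill}. The increase of drift under selection goes back to Robertson \cite{robertson}, and its description through genetic contributions is discussed in \cite{be11}. Selection by competition in pairs was studied for Muller's ratchet in \cite{gsw23}. The form of selection matters. When the expected number of offspring is exponential in $f_i$, nonrigorous work \cite{nsf10, wb12} predicts a rate that grows only logarithmically in $N$. We do not treat that case or partial linkage, and we do not take $t\to\infty$ for fixed $N$.

The remaining sections contain the proofs. The main idea is to weight each individual by $\rho$, which removes the leading effect of the genetic background on the frequency of a mutation. We control the remaining errors for all mutations at once, by bounding the operator norm of the matrix of genotypes.

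\section{The limiting fitness distribution}\label{limit}

We first fix some notation. Let $\kappa=1+s<2$ and $\ell=\log N$. We write $X\lesssim Y$ if $|X|\le CY$ for a constant $C$, which may change from line to line. A quantity is \emph{negligible} if it is $O(N^{-D})$ for every $D$, and an event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write $X\prec Y$ or $X=\Op(Y)$ if $|X|\le\ell^CY$ w.o.p.\ for a constant $C$ that does not depend on the time, individual, or mutation being considered.

We consider only times up to $N^A+2$, and w.o.p.\ no individual acquires more than $\ell$ new mutations. Thus there are only polynomially many times, individuals, and mutations, and our bounds hold for all of them simultaneously. When we apply the inequalities of Hoeffding, Bernstein, or Freedman \cite{freedman} to variables that are bounded only w.o.p., we first truncate them, which changes their means negligibly.

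We write $\|\cdot\|$ for the operator norm of a matrix, and $W_2$ for the Wasserstein distance, which is the $L^2$ distance between quantile functions.

\begin{lemma}\label{nulem}
There is a unique distribution $\nu$ with mean zero and finite variance that satisfies \eqref{fixed}. It satisfies $\nu(|z|>x)\lesssim e^{-cx^2}$ for some $c>0$. It has a bounded density with a bounded derivative, and this density is at least a constant times $e^{-z^2}$.
\end{lemma}

\begin{proof}
For a centered distribution $\nu_1$, let $\mathcal T\nu_1$ be the distribution of $(Z_1^w+Z_2^w)/2+G-E[Z^w]$, where $Z^w$ is formed from $\nu_1$. If $\nu_1$ and $\nu_2$ have quantile functions $Q_1$ and $Q_2$, then $Q_1(U)-Q_2(U)$ has variance at most $\kappa W_2(\nu_1,\nu_2)^2$. Averaging two independent copies halves this variance, so
\begin{equation}\label{contract}
W_2(\mathcal T\nu_1,\mathcal T\nu_2)\le\sqrt{\kappa/2}\;W_2(\nu_1,\nu_2).
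\end{equation}
Hence $\mathcal T$ has a unique fixed point $\nu$, which is the limit of $\mathcal T^k\delta_0$. Contraction arguments of this kind are standard for the infinitesimal model; see, for example, \cite{raoul}.

Let $Z$ have one of the distributions $\mathcal T^k\delta_0$, and let $\gamma'=E[Z^w]$, which is bounded uniformly in $k$. Suppose $E[e^{\lambda Z}]\le e^{C\lambda^2}$ for all $\lambda$, and let $y=\kappa C\lambda^2$. Because $e^x-1-x\ge0$, we have
\[
E[e^{\lambda Z^w}]\le1+\lambda\gamma'+\kappa(e^{C\lambda^2}-1)\le\lambda\gamma'+e^y.
\]
Therefore,
\[
\log E[e^{\lambda(Z^w-\gamma')}]\le y-\lambda\gamma'(1-e^{-y})\le\big(\kappa C+|\gamma'|\sqrt{\kappa C}\big)\lambda^2.
\]
The next iterate thus satisfies the same hypothesis with $(\kappa C+|\gamma'|\sqrt{\kappa C}+1)/2$ in place of $C$. This is at most $C$ if $C$ is large, so the tail bound follows by induction and Fatou's lemma. The claims about the density hold because $\nu$ is a convolution with the standard normal distribution.
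\end{proof}

\begin{lemma}\label{rholem}
There is a unique continuous $\rho\in L^2(\nu)$ that satisfies \eqref{rho}. For some constant $C$, we have
\[
\rho(z)\ge C^{-1}(1+|z|)^{-C},\qquad |\rho(z)|+|\rho'(z)|+|\rho''(z)|\le C(1+|z|).
\]
Furthermore, $\int\rho'\,d\nu=\gamma$.
\end{lemma}

\begin{proof}
Write the first equation in \eqref{rho} as $\rho=\mathcal L\rho$, and let $Z$ be the random variable in \eqref{fixed}. Then $\int\mathcal Lg\,d\nu=\int g\,d\nu$. If $\int g\,d\nu=0$, then $E[g(Z)|Z_1^w]$ and $E[g(Z)|Z_2^w]$ are orthogonal projections of $g(Z)$ onto orthogonal subspaces, and they have the same norm. Therefore,
\begin{equation}\label{Lcontract}
\int(\mathcal Lg)^2\,d\nu\le\kappa E\big[E[g(Z)|Z_1^w]^2\big]\le\frac\kappa2\int g^2\,d\nu.
\end{equation}
This gives uniqueness. It also shows that the nonnegative functions $\rho_k=\mathcal L^k1$ converge, in $L^2(\nu)$ and almost everywhere, to a solution $\rho$.

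Let $\phi$ be the standard normal density and let $R>0$. Because $Z^w$ has positive probability of being in each of $[R,R+1]$ and $[-R-1,-R]$, we have $\phi(x-z/2)\le C_RE[\phi(x-Z^w/2)]$ for all $x$ and all $|z|\le R$. It follows that $\rho_{k+1}(z)\le\kappa C_R\int\rho_k\,d\nu=\kappa C_R$ for $|z|\le R$. Since $\kappa<2$, we can choose $R$ so that $\mathcal L(1+|\cdot|)(z)\le1+|z|$ for $|z|>R$. By induction, $\rho_k(z)\lesssim1+|z|$ uniformly in $k$, so the same is true of $\rho$.

The bounds on the derivatives follow from \eqref{rho} by differentiating the normal density and using Lemma \ref{nulem}. Equation \eqref{rho} also shows that $\rho$ is positive, and that for some $R'$,
\[
\rho(z)\ge\frac{1-s}2\inf\{\rho(x):|x|\le|z|/2+R'\}.
\]
Iterating this inequality gives the lower bound.

Finally, \eqref{rho} implies that $E[\rho(Z)Z_1^w]=E[\rho(Z)Z_2^w]=E[\rho(Z)Z]$. Multiplying $Z=(Z_1^w+Z_2^w)/2+G-\gamma$ by $\rho(Z)$ and taking expectations gives $E[\rho(Z)G]=\gamma$. By Gaussian integration by parts, $E[\rho'(Z)]=\gamma$.
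\end{proof}

\begin{lemma}\label{sample}
There is a constant $c_1\in(0,1/10)$ such that the empirical distribution $\hat\nu$ of $N$ independent samples from $\nu$ satisfies $W_2(\hat\nu,\nu)\prec N^{-1/4-c_1}$.
\end{lemma}

\begin{proof}
Let $\hat F$ and $\hat Q$ be the empirical distribution and quantile functions, and let $Q=F^{-1}$. Applying Bernstein's inequality at the points $Q(k/N)$ and using monotonicity gives, uniformly in $x$,
\[
|\hat F(x)-F(x)|\prec\sqrt{F(x)(1-F(x))/N}+1/N.
\]
Let $c_2>0$ be small. By Lemma \ref{nulem}, the density of $\nu$ is at least $N^{-Cc_2}$ wherever $\min\{F,1-F\}\ge N^{-c_2}/2$. Therefore, $|\hat Q(y)-Q(y)|\prec N^{-1/2+Cc_2}$ for $y\in[N^{-c_2},1-N^{-c_2}]$.

The integral of $|\hat Q-Q|$ over the other values of $y$ is part of the area between the graphs of $\hat F$ and $F$. This part lies where $\min\{F,1-F\}\le2N^{-c_2}$, so it is $\Op(N^{-1/2-c_2/2})$. Also, w.o.p.\ $|\hat Q|\le\ell$, and the values of $y$ with $|Q(y)|>\ell$ contribute negligibly. Thus $W_2(\hat\nu,\nu)^2\prec N^{-1+2Cc_2}+N^{-1/2-c_2/2}$, which gives the result when $c_2$ is small.
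\end{proof}

\section{Structure of the induction argument}\label{setup}

Let $x_{iv}(t)$ be the indicator that individual $i$ carries mutation $v$ at time $t$. All frequencies of a mutation are taken to be zero before it appears. Our first lemma, which is proved in Section \ref{start}, shows that variation builds up at the beginning.

\begin{lemma}\label{startlem}
There is a constant $c_0\in(0,1/10)$ such that, with $t_1=\lceil N^{c_0}\rceil$, w.o.p.\ we have for $1\le t\le2t_1$,
\[
\max_vp_v(t)\le N^{-1/2},\qquad \bar f(t)-\bar f(t-1)\ge\mu/2,\qquad \bar f(t)\le N^{3c_0}.
\]
In particular, $h(t)\ge\mu t/3$ and $h(u)\le2h(t)$ for $u\le t\le2t_1$.
\end{lemma}

Fix $\eta$ and $A$, and define
\[
\eps=\frac{\min\{c_0,c_1,\eta\}}{100},\qquad t_0=\lceil N^\eps\rceil,\qquad S=N^{2\eps},\qquad p_*=N^{\eps/4-1}.
\]
The quantity
\[
L(t)=\sum_v\frac{p_v(t)(1-p_v(t))}{p_v(t)+p_*}
\]
is roughly the number of mutations that are neither very rare nor close to fixation. For $t\le t_0$ it is at most the number of mutations so far, which is $O(N^{1+\eps})$ w.o.p. Let $T$ be the first time $t\ge t_0$ at which one of the following occurs:
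\begin{enumerate}
\item $L(t)>SN$;
\item $t\ge t_1$ and $h(t)<N^{c_0/4}$;
\item $t>N^A$.
\end{enumerate}
When we say that a bound holds for $t<T$, we mean that the probability that $t<T$ and the bound fails is negligible. By Lemma \ref{startlem} and the inequality $h\le2L$, we have
\begin{equation}\label{sigmarange}
N^{\eps/2}\lesssim\sigma(t)\lesssim N^{1/2+\eps}\qquad\mbox{for }t_0/4\le t<T.
\end{equation}

Define the standardized fitnesses and the weighted frequencies by
\[
z_i(t)=\frac{f_i(t)-\bar f(t)}{\sigma(t)},\qquad q_v(t)=\frac{\sum_i\rho(z_i(t))x_{iv}(t)}{\sum_i\rho(z_i(t))}.
\]
Whenever $\max_i|z_i|\prec1$, Lemma \ref{rholem} gives
\begin{equation}\label{pq}
p_v\prec q_v\prec p_v,\qquad 1-p_v\prec1-q_v\prec1-p_v.
\end{equation}
Let
\[
\alpha(t)=\frac{\gamma}{2\sigma(t)},\qquad\chi=\frac{\beta}{2N},\qquad\delta(t)=\frac1{\sigma(t)}+N^{-1/4-c_1}.
\]
We count the mutations with frequency near $1/\theta$ by using the functions
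\[
k_\theta(p)=\theta p(1-p)e^{-\theta p},\qquad g_\theta(p)=\frac{\theta p(1-p)}{(1-p+\theta p)^2}.
\]
Let $K(t,\theta)=\sum_vk_\theta(q_v(t))$ and $H(t,\theta)=\sum_vg_\theta(q_v(t))$. The next lemma is the heart of the proof. It says that the weighted frequencies behave collectively like Wright--Fisher diffusions with selective advantage $\alpha(t)$ in a population of size $N/\beta$.

\begin{lemma}\label{mainlem}
The following hold for $t_0\le t<T$, where $q$, $\sigma$, $\alpha$ and $\delta$ are evaluated at time $t$.
\begin{enumerate}
\item We have $\max_i|z_i(u)|\prec1$ for $u\in\{t,t+1\}$, and $\bar f(t+1)-\bar f(t)=\sigma(\gamma+\Op(\delta))$.
\item We have $H(t,1)=h(t)+\Op(S\sqrt N)$.
\item Simultaneously for all $\theta\in[1,1/p_*]$ and $\varphi\in\{k_\theta,g_\theta\}$, we have
\begin{align*}
&\sum_v\varphi(q_v(t+1))-\sum_v\varphi(q_v)\\
&\qquad=\sum_vq_v(1-q_v)\big(\alpha\varphi'(q_v)+\chi\varphi''(q_v)\big)+\mu\varphi'(0)+\Op(\mathcal E(t,\theta)),
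\end{align*}
where
\[
\mathcal E(t,\theta)=S\big(\sigma^{-1/2}+(\theta/N)^{1/2}+N^{-c_1/2}\big)(\theta+\alpha N).
\]
\end{enumerate}
\end{lemma}

Lemma \ref{mainlem} is proved in Sections \ref{fitness} and \ref{frequencies}. Here we use it to obtain the next lemma, and then to prove Theorem \ref{mainth} and Corollary \ref{maincor}. Let $K_*=\mu/\chi=2N\mu/\beta$, and for $r\le t$ let
\[
e(r,t)=\max_{r\le u<t}\sigma(u)^{-1/2}+N^{-c_1/2},\qquad \mathcal A(r,t)=\prod_{u=r}^{t-1}(1+\alpha(u)).
\]

\begin{lemma}\label{spectrum}
The following hold.
\begin{enumerate}
\item If $t_0\le r\le t\le T$ and $N^{1/20}\le\theta\le1/p_*$, then
\[
K(t,\theta)-K_*=D\,(K(r,\theta_r)-K_*)+\Op\Big(SN\big(e(r,t)+\sqrt{\theta/N}\big)\Big)
\]
for some $\theta_r\in[N^{1/20},1/p_*]$ and some $D$ with
\[
0\le D\le\min\Big\{\frac{N}{\mathcal A(r,t)},\ \frac1{1+\chi\theta(t-r)}\Big\}.
\]
\item Suppose $t_0\le t\le T$ and $1\le\theta\le N^{1/10}$. Let $r$ be the largest time in $[t_0,t]$ such that $\theta_r=\theta\mathcal A(r,t)$ exceeds $N^{1/10}$. Then
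\[
H(t,\theta)=\int_{N^{-1/20}}^{\ell^2}e^{-y}K(r,y\theta_r)\,dy+\Op(SNe(r,t)).
\]
If there is no such time, then $H(t,\theta)\prec N^{1+\eps}+SNe(t_0,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda(p)=p(1-p)/(p+p_*)$. By \eqref{pq}, we have $\sum_v\lambda(q_v(t))\prec SN$ for $t<T$. For $1\le\theta\le2/p_*$, the functions $k_\theta$ and $g_\theta$, and the results of applying $\theta\partial_\theta$ to them once or twice, are all $O(\lambda(p))$. Direct calculation gives
\begin{align*}
p(1-p)k_\theta'&=\theta\partial_\theta k_\theta+O(\lambda/\theta), &
p(1-p)k_\theta''&=-\theta(\theta\partial_\theta k_\theta+k_\theta)+O(\lambda),\\
p(1-p)g_\theta'&=\theta\partial_\theta g_\theta, &
p(1-p)g_\theta''&=O(\theta\lambda),
\end{align*}
and $k_\theta'(0)=g_\theta'(0)=\theta$.

For $\theta\ge N^{1/20}$, part 3 of Lemma \ref{mainlem} therefore gives
\[
K(u+1,\theta)-K(u,\theta)=(\alpha-\chi\theta)\,\theta\partial_\theta K(u,\theta)-\chi\theta(K(u,\theta)-K_*)+\Op(\mathcal E(u,\theta)).
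\]
Since $(\alpha+\chi\theta)^2SN\lesssim\mathcal E(u,\theta)$, Taylor's theorem lets us rewrite this as
\begin{equation}\label{Krec}
K(u+1,\theta)-K_*=\frac{K(u,\theta')-K_*}{1+\chi\theta}+\Op(\mathcal E(u,\theta)),\qquad\theta'=\frac{(1+\alpha(u))\theta}{1+\chi\theta}.
\end{equation}
Let $\theta_t=\theta$, and define $\theta_u=\theta_{u+1}'$ backwards in time. Note that $\theta'$ lies between $\theta$ and $\alpha(u)/\chi$. By \eqref{sigmarange}, all of the $\theta_u$ therefore stay in $[N^{1/20},1/p_*]$, and $\sqrt{\theta_u/N}\lesssim\sqrt{\theta/N}+e(r,t)$ for $r\le u\le t$.

Let
\[
D_u=\prod_{j=u+1}^t\frac1{1+\chi\theta_j}=\frac{\theta_u}{\theta\mathcal A(u,t)}.
\]
The recursion $1/\theta_u=(1/\theta_{u+1}+\chi)/(1+\alpha(u))$ gives $\mathcal A(u,t)/\theta_u\ge1/\theta+\chi(t-u)$. Both bounds on $D=D_r$ follow. When we iterate \eqref{Krec}, the error made at time $u$ is multiplied by $D_{u+1}$. We have
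\[
\sum_uD_{u+1}\theta_{u+1}\lesssim\chi^{-1}\sum_u(D_{u+1}-D_u)\lesssim N.
\]
Because $D_u\le\min\{1,N/\mathcal A(u,t)\}$, we also have $\sum_uD_{u+1}\alpha(u)\lesssim\ell$. This proves part 1.

Now suppose $\theta\le N^{1/10}$. Then $\theta\le N^{-1/3}\alpha N$ by \eqref{sigmarange}. The terms in Lemma \ref{mainlem} that involve $\chi$ and $\mu$ are $\Op(\theta S)$, so
\[
H(u+1,\theta)=H\big(u,(1+\alpha(u))\theta\big)+\Op\big(SN\alpha(u)e(u,u+1)\big).
\]
Iterate this back to time $r$, or to time $t_0$ if $r$ does not exist. The $\alpha(u)$ that occur sum to $O(\ell)$. The last claim follows because $H(t_0,\cdot)$ is at most the number of mutations at time $t_0$.

If $r$ exists, then $r<T$ and $N^{1/10}<\theta_r\le2N^{1/10}$. For large $\theta$,
\[
\int_0^\infty e^{-y}k_{y\theta}(p)\,dy=\frac{\theta p(1-p)}{(1+\theta p)^2}=g_\theta(p)\big(1+O(1/\theta)\big).
\]
Because $k_\theta\le\lambda$ for all $\theta\le1/p_*$, the range $y<N^{-1/20}$ contributes $\Op(SN\cdot N^{-1/20})$ to $H(r,\theta_r)$. The range $y>\ell^2$ contributes negligibly. Part 2 follows.
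\end{proof}

\begin{proof}[Proof of Theorem \ref{mainth}]
We first show that $T>N^A$ w.o.p. By \eqref{sigmarange}, we have $e(t_0,T)\lesssim N^{-\eps/4}$. Also, $\sqrt{\theta/N}\le N^{-\eps/8}$ for $\theta\le1/p_*$, and $K(t_0,\cdot)\lesssim N^{1+\eps}$. Part 1 of Lemma \ref{spectrum} with $r=t_0$ therefore gives
\[
K(t,\theta)\prec SN\cdot N^{-\eps/8}\qquad\mbox{for }t_0\le t\le T,\ N^{1/20}\le\theta\le1/p_*.
\]
Part 2 then gives the same bound for $H(t,\theta)$ when $1\le\theta\le N^{1/10}$. The function $\lambda$ is bounded by a constant times a sum of $O(\ell)$ of the functions $k_\theta$ and $g_\theta$, with the values of $\theta$ spaced by factors of $2$ in these two ranges. Using \eqref{pq}, we get $L(T)\prec SN\cdot N^{-\eps/8}$. Thus w.o.p.\ the first condition in the definition of $T$ does not occur at time $T$.

If $T\le2t_1$, then Lemma \ref{startlem} rules out the second condition. If $T>2t_1$, apply part 1 of Lemma \ref{spectrum} with $r=t_1$, $t=T$ and $\theta=N^{1-c_0/2}$. Then $D\lesssim N^{-c_0/2}$ and
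\begin{equation}\label{esmall}
Se(t_1,T)\lesssim N^{2\eps}\big(N^{-c_0/16}+N^{-c_1/2}\big)\lesssim N^{-3c},\qquad c=\frac{\min\{c_0,c_1\}}{100}.
\end{equation}
Since $K\ge0$, it follows that $K(T,\theta)\ge K_*/2$ w.o.p. Because $K(T,\theta)\prec\theta h(T)$, we get $N^{c_0/2}\prec h(T)$. This rules out the second condition, so $T>N^A$ w.o.p.

Now let $N^{1/2+2\eps}\le t\le N^A$, and recall that $\alpha\gtrsim N^{-1/2-\eps}$. In part 2 of Lemma \ref{spectrum} with $\theta=1$, the time $r$ therefore exists and is at least $t/2$. Furthermore, $1/\mathcal A(t_1,r)$ is negligible. Part 1, applied between times $t_1$ and $r$, together with \eqref{esmall}, gives
\[
K(r,y\theta_r)=K_*+\Op(N^{1-3c})\qquad\mbox{for }N^{-1/20}\le y\le\ell^2.
\]
Hence $H(t,1)=K_*+\Op(N^{1-3c})$. Part 2 of Lemma \ref{mainlem} now gives \eqref{het}. It also gives $\sigma(t)=\sqrt{N\mu/\beta}\,(1+\Op(N^{-3c}))$, so \eqref{speed} follows from part 1 of Lemma \ref{mainlem}.
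\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
By Lemma \ref{startlem}, part 1 of Lemma \ref{mainlem}, and \eqref{sigmarange}, the mean at time $\lceil N^{1/2+2\eps}\rceil$ is $\Op(N^{1+3\eps})$, which is much smaller than $t_N\sqrt N$. We have just shown that \eqref{speed} holds from this time on, which gives the first claim.

For $s=0$, the fixed point of $\mathcal T$ is the normal distribution with variance $2$. By \eqref{contract}, $\nu$ converges to this distribution in $W_2$ as $s\to0$. If $Z$ and $Z'$ are independent with distribution $\nu$, then $\gamma=(s/2)E|Z-Z'|\sim s\sqrt{2/\pi}$. Finally, $\rho-1=\sum_{k\ge0}\mathcal L^k(w\circ F-1)$, so \eqref{Lcontract} gives $\beta=1+O(s^2)$.
\end{proof}

\section{Following the process until time $2t_1$}\label{start}

At first, two parents are unlikely to share a mutation, so the copies of all mutations are transmitted in the same way. We use this symmetry to show that no mutation can grow much faster than the total number of mutations does.

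\begin{proof}[Proof of Lemma \ref{startlem}]
Let $R=N^{3c_0}$. The constants $C$ in this proof do not depend on $c_0$. If both parents have at most $k$ mutations, then by Hoeffding's inequality, w.o.p.\ their offspring has at most $k+\ell\sqrt{2k}+\ell$. Therefore, w.o.p.\ nobody has more than $C(\ell t_1)^2\le R/2$ mutations up to time $2t_1$. The weight $w_i$ is nondecreasing in $f_i$, so the conditional mean of $\bar f(t)-\bar f(t-1)$ is at least $\mu$. Its fluctuations are $\Op(R/\sqrt N)$. This proves the two claims about $\bar f$.

We bound the frequencies by induction. Fix $t\le2t_1$, and suppose all frequencies are at most $N^{-1/2}$ before time $t$. Let $\pi_u(k)$ be the fraction of individuals at time $u$ that have $k$ mutations, and let $\hat\pi_u(k)=k\pi_u(k)$. Let $\pi_u^v(k)$ be the fraction that have $k$ mutations including $v$. Let $w_u(k)\in[1-s,\kappa]$ be the weight that \eqref{weights} would give to an individual with $k$ mutations.

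Given the populations, consider the Markov chain on $\{1,2,\dots\}$ which at time $u$ moves from $k$ to
\[
1+\mathrm{Binomial}(k-1+B_u,1/2)+\mathrm{Poisson}(\mu),
\]
where $B_u$ has distribution $w_u\pi_u$. Let $\mathcal K_u(k,\cdot)$ be its transition probability multiplied by $w_u(k)$.

Suppose for a moment that the mutations of the two parents were treated as distinct. Then the conditional mean of $\pi_{u+1}^v$ would be $\pi_u^v\mathcal K_u$. Also, $(\hat\pi_u\mathcal K_u)(k)$ would be the expected number of mutations inherited by an offspring, on the event that it has $k$ mutations in all. This is at most the conditional mean of $\hat\pi_{u+1}(k)$.

In fact, whatever the first parent is, the second shares a mutation with it with probability at most $\kappa RN^{-1/2}$. Combining this with Bernstein's inequality for each $k\le R$, we see that w.o.p., for $u<t$ and every mutation $v$ present at time $u$,
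\begin{equation}\label{token}
\hat\pi_u\mathcal K_u\le\hat\pi_{u+1}+e_u,\qquad \pi_{u+1}^v=\pi_u^v\mathcal K_u+e_u^v,
\end{equation}
where
\[
\sum_kk|e_u(k)|\le R^CN^{-1/2},\qquad\sum_kk|e_u^v(k)|\le R^CN^{-3/4}.
\]
The rest of the argument is deterministic.

Let $\Gamma_u=\mathcal K_u\cdots\mathcal K_{t-1}1$, and let $\Gamma^*$ be the supremum of $\Gamma_u(k)/k$ over $k\ge1$ and $1\le u\le t$, which is finite. Iterating the first part of \eqref{token} gives
\[
\sum_k\hat\pi_u(k)\Gamma_u(k)\le\bar f(t)+t\Gamma^*R^CN^{-1/2}.
\]
The measure $\hat\pi_u$ has mass at least $\mu/2$. Hence there is some $k'\le R$ with $\Gamma_u(k')\le R^C(1+\Gamma^*N^{-1/2})$.

Start two copies of the chain from $k$ and $k'$ at time $u$. Couple them by using the same randomness, except for the coins of the $|k-k'|$ extra mutations. After $j$ steps, their states $k_j$ and $k_j'$ differ by a Binomial$(|k-k'|,2^{-j})$ random variable. This variable is independent of the smaller state, whose mean is $O(R)$. Therefore, $E[k_j;\,k_j\ne k_j']\le CR^22^{-j}k$. For $u\le t-j$, it follows that
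\[
\Gamma_u(k)\le\Big(\frac\kappa{1-s}\Big)^j\Gamma_u(k')+C\Big(\frac\kappa2\Big)^jR^2\Gamma^*k.
\]
For $u>t-j$, we have $\Gamma_u\le\kappa^j$. Taking $j$ to be a large multiple of $\log R$ gives
\[
\Gamma^*\le R^C(1+\Gamma^*N^{-1/2})+\Gamma^*/2.
\]
If $c_0$ is small enough, then $\Gamma^*\le R^C$. Now iterate the second part of \eqref{token} from the time when $v$ appears. We get $p_v(t)\le R^CN^{-3/4}$, which is at most $N^{-1/2}$ if $c_0$ is small enough. This completes the induction. The last claims follow because $(1-N^{-1/2})\bar f\le h\le\bar f$.
\end{proof}

\section{Following the fitness distribution until time $T$}\label{fitness}

Let $m=\lceil\ell^2\rceil$ and $M=2m^2$. The estimates in this section and the next look back over $O(M)$ generations, which is far fewer than $t_0$.

We use the following consequence of the matrix Chernoff inequality \cite[Theorem 1.1]{tropp}. Let $X_i$ be independent positive semidefinite matrices whose dimension is polynomial in $N$, with $\|X_i\|\le R$. Then for each fixed $\tau>0$, w.o.p.
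\begin{equation}\label{chernoff}
\Big\|\sum_iX_i\Big\|\le(1+\tau)\Big(\Big\|\sum_iE[X_i]\Big\|+R\ell^2\Big).
\end{equation}

\subsection{The pedigree}

Let $x(t)$ be the matrix with entries $x_{iv}(t)$ and rows $x_i(t)$. Let $\Pi(t)$ be the $N\times N$ stochastic matrix whose $i$th row puts mass $1/2$ on each parent of individual $i$ of generation $t$. Write
\[
x(t)=\Pi(t)x(t-1)+\Xi(t).
\]
Given the parents, the entries of $\Xi(t)$ for old mutations are independent. They equal $\pm1/2$ with equal probabilities where the parents differ, and they are zero elsewhere. With $\Pi_{u,t}=\Pi(t)\cdots\Pi(u+1)$, we have
\begin{equation}\label{window}
x(t)=\Pi_{t-m,t}\,x(t-m)+\sum_{u=t-m+1}^t\Pi_{u,t}\,\Xi(u).
\end{equation}
Let $J=I-N^{-1}\one\one^\top$ be the centering matrix.

\begin{lemma}\label{pedigree}
The column sums of $\Pi(t)$ are $\Op(1)$. For $u\le t\le u+m$, we have $\|\Pi_{u,t}\|\prec1$. Also, w.o.p.\ $\|J\Pi_{t-m,t}\|$ is negligible.
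\end{lemma}

\begin{proof}
The number of times that an individual is chosen as a parent is binomial with mean at most $2\kappa$, which gives the first claim.

Let $V(t)=N^{-1}\Pi_{u,t}^\top J\Pi_{u,t}$ be the empirical covariance matrix of the rows of $\Pi_{u,t}$. Given the past, the rows of $\Pi_{u,t+1}$ are independent probability vectors. Each is the average of two independent rows of $\Pi_{u,t}$, chosen with weights at most $\kappa$, so its covariance matrix is at most $(\kappa/2)V(t)$. Hence $E[\operatorname{tr}V(u+m)]\le(\kappa/2)^m$, and Markov's inequality gives the last claim.

By \eqref{chernoff}, there is a constant $\lambda_0<1$ such that $\|V(t+1)\|\le\lambda_0\|V(t)\|+\Op(1/N)$. Because $\|V(u)\|=1/N$, we get $\|J\Pi_{u,t}\|\prec1$. Finally,
\[
\one^\top\Pi_{u,t+1}-\one^\top\Pi_{u,t}=(\one^\top\Pi(t+1)-\one^\top)J\Pi_{u,t}
\]
has length $\Op(\sqrt N)$. Summing over at most $m$ generations shows that $\one^\top\Pi_{u,t}$ has length $\Op(\sqrt N)$, which gives the second claim.
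\end{proof}

\begin{lemma}\label{lagged}
Let $c_v$ be bounded coefficients that are determined at time $t-m$, with a common value for all later mutations. Suppose $B\ge1$ and $\sum_vc_v^2|x_{iv}(u)-x_{jv}(u)|\prec B$ for all $i$, $j$ and $t-m\le u<t$. Then for all $i$ and $j$,
\[
\sum_vc_v(x_{iv}(t)-x_{jv}(t))\prec\sqrt B.
\]
\end{lemma}

\begin{proof}
By Hoeffding's inequality, every entry of the vector $\Xi(u)c$ is $\Op(\sqrt B)$. The matrices $\Pi_{u,t}$ are stochastic, so the result follows from \eqref{window} and the last claim of Lemma \ref{pedigree}.
\end{proof}

\subsection{Genetic distances}

\begin{lemma}\label{distance}
Let $\omega_v\in[0,1]$ be determined at time $t-M$, with $\omega_v=1$ for all later mutations. Define
\[
D_{ij}(u)=\sum_v\omega_v|x_{iv}(u)-x_{jv}(u)|,\qquad\Lambda(u)=\sum_v\omega_vp_v(u)(1-p_v(u)),
\]
and let $\Lambda^*=1+\max_{t-M\le u\le t}\Lambda(u)$. Then $D_{ij}(u)\prec\Lambda^*$ for $t-m\le u\le t$, and
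\[
\max_i\bigg(\frac1N\sum_j(D_{ij}(t)-2\Lambda(t))^2\bigg)^{1/2}+|\Lambda(t+1)-\Lambda(t)|\prec\sqrt{\Lambda^*}+\frac{\Lambda^*}{\sqrt N}.
\]
\end{lemma}

\begin{proof}
The average of all entries of $D(u)$ is $2\Lambda(u)$. Let $d(u)$ be the largest entry. Given their parents, two distinct offspring are independent. Apart from new mutations, their expected distance is the average of the four distances between their parents. By Hoeffding's inequality,
\begin{equation}\label{Drec}
D(u+1)=\Pi(u+1)D(u)\Pi(u+1)^\top-\Delta(u+1)+E(u+1),
\end{equation}
where the entries of $E(u+1)$ are $\Op(1+\sqrt{d(u)})$. Here $\Delta(u+1)$ is a diagonal matrix with entries in $[0,d(u)]$, which accounts for the fact that $D_{ii}=0$.

Suppose $u\ge t-M+m$, and let $d^*=\max_{u-m\le r<u}d(r)$. Iterating \eqref{Drec} $m$ times and using Lemma \ref{pedigree}, we get
\[
D_{ij}(u)=d_0-\hat\Delta_{ij}+\Op(1+\sqrt{d^*}),\qquad\hat\Delta=\sum_{r=u-m+1}^u\Pi_{r,u}\Delta(r)\Pi_{r,u}^\top,
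\]
where $d_0$ does not depend on $i$ or $j$. The matrix $\hat\Delta$ has nonnegative entries, and $\|\hat\Delta\|\prec d^*$. Therefore, each of its rows has root mean square $\Op(d^*/\sqrt N)$. Averaging over $i$ and $j$ gives
\[
d_0=2\Lambda(u)+\Op(1+\sqrt{d^*}+d^*/\sqrt N).
\]
In particular, w.o.p.\ $d(u)\le2\Lambda^*+\ell^C+d^*/2$.

All distances are bounded by a power of $N$. Iterating the last inequality over $m$ consecutive blocks of $m$ generations therefore gives $d(u)\prec\Lambda^*$ for $t-m\le u\le t$. The bound on the rows of $D(t)$ follows by taking $u=t$ above. To bound $\Lambda(t+1)-\Lambda(t)$, average \eqref{Drec} over all entries. Then use the bound on the rows of $D(t)$ and the fact that the column sums of $\Pi(t+1)$ are $\Op(1)$ and average to one.
\end{proof}

\subsection{Convergence of the fitness distribution}

Let $\nu_t$ be the empirical distribution of the $z_i(t)$, which has mean zero. If $Q_t$ is its quantile function, then $w_i(t)$ is the average of $w$ over the interval on which $Q_t=z_i(t)$. Consequently, the standardized fitness of a parent has the distribution of $Q_t(U)$.

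Consider an offspring in generation $t+1$ that has parents $a$ and $a'$ and carries $f'$ mutations. Define
\[
\zeta=\frac{f'-\bar f(t)}{\sigma(t)}-\gamma.
\]
From now on, $E$ denotes conditional expectation given the history up to time $t$.

\begin{lemma}\label{shape}
The following hold for $t_0/2\le t<T$, where $\delta=\delta(t)$.
\begin{enumerate}
\item We have $h(t+1)=h(t)(1+\Op(\delta))$.
\item For $u\in\{t,t+1\}$, we have $\max_i|z_i(u)|\prec1$ and $W_2(\nu_u,\nu)\prec\delta$.
\item There is a coupling with a standard normal random variable $G$, independent of $(a,a')$, such that
\[
\zeta=\frac{z_a+z_{a'}}2+G-\gamma+e,\qquad\max_iE[e^2\,|\,a=i]\prec\delta^2.
\]
\item We have $\bar f(t+1)-\bar f(t)=\sigma(t)(\gamma+\Op(\delta))$.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that $h(u)\le2h(t)$ for $t-M\le u\le t$ whenever $t_0/4\le t<T$. For $t\le2t_1$, this is in Lemma \ref{startlem}. Whenever the claim holds at time $t$, Lemma \ref{distance} with $\omega\equiv1$ gives part 1 at that time. Because $\delta$ is at most a negative power of $N$, the claim follows for all $t$ by induction. We also see that $\sigma$ and $\delta$ change by at most a constant factor over $M$ generations.

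Lemma \ref{distance} shows that all distances are $\Op(\sigma^2)$. Lemma \ref{lagged} with $c_v=1$ then gives $\max_i|z_i|\prec1$ at times $t$ and $t+1$.

If the parents differ by $d$ mutations, then $f'-(f_a+f_{a'})/2$ is the sum of $B-d/2$ and a Poisson random variable, where $B$ is Binomial$(d,1/2)$. Tusn\'ady's lemma \cite{bm89} states that $B$ can be coupled with $G$ so that $|B-d/2-\sqrt d\,G/2|\le1+G^2/8$. Also,
\[
\bigg|\frac{\sqrt d}{2\sigma}-1\bigg|\le\frac{|d-2h|}{2h}.
\]
Part 3 now follows from Lemma \ref{distance}.

By part 3 and \eqref{contract}, the distribution of $\zeta-E[\zeta]$ is within $\sqrt{\kappa/2}\,W_2(\nu_t,\nu)+\Op(\delta)$ of $\nu$. Couple the $N$ independent copies of $\zeta-E[\zeta]$ optimally with independent samples from $\nu$. The differences are $\Op(1)$, so we can apply the scalar case of \eqref{chernoff} to the sum of their squares, and Lemma \ref{sample} to the samples from $\nu$. Centering the empirical distribution can only bring it closer to $\nu$. Rescaling it by $\sigma(t)/\sigma(t+1)$ moves it by $\Op(\delta)$. Thus, for some constant $\lambda_0<1$,
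\[
W_2(\nu_{t+1},\nu)\le\lambda_0W_2(\nu_t,\nu)+\Op(\delta).
\]
Everything so far is valid from time $t_0/4$ on, so we may iterate this bound over $m$ generations. This completes the proof of part 2.

It follows that the distribution of $z_a$ is within $\Op(\delta)$ of that of $Z^w$, and that the distribution of $\zeta$ is within $\Op(\delta)$ of $\nu$. In particular, $E[\zeta]\prec\delta$, and part 4 follows from Hoeffding's inequality.
\end{proof}

\section{Following the mutation frequencies until time $T$}\label{frequencies}

In this section, quantities without a time argument are evaluated at time $t$. Let $P_v=q_v+p_*$, let $P$ be the diagonal matrix with these entries, and let $\|y\|_P^2=\sum_vy_v^2/P_v$. We call a mutation \emph{old} if it appeared by time $t$. For the $i$th offspring, let $X_i$ be the restriction of $x_i(t+1)$ to the old mutations, and let $\zeta_i$ be its value of $\zeta$. Given the past, the vectors
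\[
Y_i=\rho(\zeta_i)(X_i-q)
\]
are independent and identically distributed.

\subsection{The change in one generation}

\begin{lemma}\label{onestep}
Suppose $t_0/2\le t<T$. For the old mutations, we have
\begin{equation}\label{dq}
q(t+1)-q=\frac1N\sum_iY_i+\frac1N\sum_ie_i'(X_i-q),\qquad\max_i|e_i'|\prec\delta,
\end{equation}
and
\begin{equation}\label{EY}
E[Y_1]=\frac1N\sum_ie_i(x_i-q)+b,\qquad b_v=E\big[\psi(a,a')(x_{av}-x_{a'v})^2\big].
\end{equation}
Here $N^{-1}\sum_ie_i^2\prec\delta^2$ and $\max_i|e_i|\prec\sqrt\delta$, while $\psi(a,a')\prec1/\sigma$ and $E[\psi(a,a')]=(\alpha/2)(1+\Op(\delta))$. Furthermore, for every mutation,
\begin{equation}\label{slow}
|q_v(t+1)-q_v|\prec\sqrt\delta\,P_v+\sqrt{P_v/N}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{shape}, we have $z_i(t+1)=\zeta_i+\Op(\delta)$, and the average of the $\rho(z_i(t+1))$ is $1+\Op(\delta)$. This gives \eqref{dq}.

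Write $X_1=(x_a+x_{a'})/2+\Xi_1$. By the symmetry between the parents, the contribution of $(x_a+x_{a'})/2-q$ to $E[Y_1]$ is
\[
\frac1N\sum_iw_iE[\rho(\zeta)\,|\,a=i]\,(x_i-q).
\]
Since $\sum_i\rho(z_i)(x_i-q)=0$, this is the first term in \eqref{EY}, with $e_i=w_iE[\rho(\zeta)\,|\,a=i]-\rho(z_i)$. By \eqref{rho} and Lemmas \ref{rholem} and \ref{shape},
\[
e_i\prec\delta+|w_i-w(F(z_i))|.
\]
Let $V$ be uniform on $[0,1]$. Then $w_i-w(F(z_i))$ is the conditional mean of $w(F(Q(V)))-w(F(Q_t(V)))$ given $Q_t(V)=z_i$. Because $F$ is Lipschitz, its root mean square over $i$ is $O(W_2(\nu_t,\nu))$. Its maximum is at most twice the uniform distance between the distribution functions of $\nu_t$ and $\nu$. This distance is $O(W_2(\nu_t,\nu)^{1/2})$, because $\nu$ has a bounded density. The bounds on $e_i$ follow.

If the parents differ at $v$, then changing $\Xi_{1v}$ from $-1/2$ to $1/2$ increases $\zeta$ by $1/\sigma$. Therefore,
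\[
E[\rho(\zeta)\Xi_{1v}\,|\,a,a']=\frac1{4\sigma}E[\rho'(\zeta)\,|\,a,a']+\Op(\sigma^{-2}).
\]
The left-hand side is the same for all such $v$, and we call it $\psi(a,a')$. If the parents are identical, we define $\psi$ to be the first term on the right-hand side. The claims about $\psi$ hold because $E[\rho'(\zeta)]=\gamma+\Op(\delta)$ by Lemmas \ref{rholem} and \ref{shape}.

For an old mutation, we have $p_v(t+1)\prec p_v\prec P_v$. The terms involving $e'$, $e$ and $b$ are therefore $\Op(\sqrt\delta\,P_v)$. By Bernstein's inequality, the average of the $Y_{iv}$ is within $\Op(\sqrt{P_v/N})$ of its mean. For a new mutation, $q_v(t+1)\prec1/N$. This proves \eqref{slow}.
\end{proof}

The right-hand side of \eqref{slow} is $O(N^{-\eps/8}P_v)$. Thus w.o.p.\ each $P_v$ changes by at most a factor of $2$ over any $2M$ consecutive generations between $t_0/2$ and $T$. We use this below without further comment.

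\subsection{Bounding the correlations between loci}

\begin{lemma}\label{LD}
The following hold for $t_0\le t<T$.
\begin{enumerate}
\item Both $(x(t)-\one q^\top)P^{-1/2}$ and $(x(t+1)-\one q^\top)P^{-1/2}$ have operator norm $\Op(\sqrt{SN})$. In particular, $\|q(t+1)-q\|_P\prec\sqrt S$ and $\|p-q\|_P\prec\sqrt S$.
\item Let $1\le\theta\le1/p_*$ and $n=N/\theta$. Let $c$ be a function on $[0,1]$ with $|c(p)|\lesssim1/(1+\theta p)$ and $|c'(p)|\lesssim\theta/(1+\theta p)$. Summing over old mutations, define
\[
y_i=\sum_vc(q_v)(x_{iv}-q_v),\qquad y_i'=\sum_vc(q_v)(X_{iv}-q_v).
\]
Then $N^{-1}\sum_iy_i^2$, $N^{-1}\sum_i(y_i')^2$ and $E[(y_1')^2]$ are all $\Op(S^2n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{distance} with $\omega_v=p_*/P_v(t-M)$. By \eqref{pq} and the definition of $T$, we have $\Lambda^*\prec p_*SN$. Hence, for $3t_0/4\le t<T$,
\begin{equation}\label{diam}
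\max_{i,j}\|x_i-x_j\|_P^2\prec SN.
\end{equation}

Given the parents, the rows of the old part of $\Xi(t+1)P^{-1/2}$ are independent and centered. By \eqref{diam}, their squared lengths are $\Op(SN)$. The sum of their covariance matrices is diagonal. By Lemma \ref{pedigree}, its entries are $\Op(Np_v/P_v)=\Op(N)$. The rows of the new part have disjoint supports and squared lengths $\Op(1/p_*)$. Thus \eqref{chernoff} gives $\|\Xi(t+1)P^{-1/2}\|\prec\sqrt{SN}$.

Combining this with \eqref{window} and Lemma \ref{pedigree} gives $\|Jx(t)P^{-1/2}\|\prec\sqrt{SN}$. Now
\begin{equation}\label{recenter}
x(t)-\one q^\top=(I-\one\varpi^\top)Jx(t),\qquad\varpi_i=\frac{\rho(z_i)}{\sum_j\rho(z_j)},
\end{equation}
and $\|I-\one\varpi^\top\|\prec1$. This proves the first bound in part 1. The second follows from
\[
x(t+1)-\one q^\top=\Pi(t+1)(x(t)-\one q^\top)+\Xi(t+1).
\]
The vectors $q(t+1)-q$ and $p-q$ are averages of the rows of $x(t+1)-\one q^\top$ and $x(t)-\one q^\top$, with weights $\Op(1/N)$. This gives the rest of part 1, which we have in fact proved for all $t\ge7t_0/8$.

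For part 2, write $c(q_v)=c(q_v(t-m))+c_v'$. Since $c(q_v)^2\lesssim1/(\theta P_v)$, the bound \eqref{diam} shows that Lemma \ref{lagged} applies to the coefficients $c(q_v(t-m))$ with $B=Sn$. These coefficients therefore contribute $\Op(\sqrt{Sn})$ to every entry of $Jy$.

For the remainder, $|c_v'|\lesssim|q_v-q_v(t-m)|/P_v$. By part 1, we get $\sum_vP_v(c_v')^2\prec S$. Another application of part 1 shows that the coefficients $c_v'$ contribute $\Op(S)$ to the root mean square of $Jy$. The bound on $y$ now follows from \eqref{recenter}.

Finally, $y_i'$ is the average of the values of $y$ at the two parents, plus a sum of independent centered terms. By \eqref{diam} and Hoeffding's inequality, this sum is $\Op(\sqrt{Sn})$. The bounds on $y'$ follow because the weights $w_i$ and the column sums of $\Pi(t+1)$ are $\Op(1)$.
\end{proof}

\subsection{The diffusion approximation}

\begin{proof}[Proof of Lemma \ref{mainlem}]
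Part 1 is contained in Lemma \ref{shape}. For part 2, note that
\[
H(t,1)-h=-\sum_v(1-2q_v)(p_v-q_v)+\sum_v(p_v-q_v)^2.
\]
By Lemma \ref{LD}, with $c(p)=1-2p$ and $\theta=1$, the first sum is $\Op(S\sqrt N)$ and the second is $\Op(S)$.

It remains to prove part 3. All terms there have derivatives in $\theta$ that are bounded by a power of $N$. It therefore suffices to consider polynomially many values of $\theta$, and so we may fix $\theta$. Let $n=N/\theta$. Both choices of $\varphi$ satisfy $\varphi(0)=0$ and
\begin{equation}\label{derivs}
|\varphi^{(k)}(p)|\lesssim\theta^k(1+\theta p)^{-k}\qquad\mbox{for }k=1,2,3.
\end{equation}
In particular, $|\varphi'(q_v)|\lesssim1/P_v$ and $|\varphi''(q_v)|\lesssim\theta/P_v$. Recall also that $\sum_vq_v(1-q_v)/P_v\prec SN$.

\medskip\noindent\emph{New mutations.} A new mutation in offspring $i$ has weighted frequency $(\rho(\zeta_i)+e_i')/N$. The number of new mutations in an offspring affects $\zeta_i$ only by $\Op(1/\sigma)$, and $E[\rho(\zeta)]=1+\Op(\delta)$. By Hoeffding's inequality, the new mutations contribute
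\begin{equation}\label{new}
\mu\varphi'(0)+\Op(\theta\delta+\theta/n).
\end{equation}

\medskip\noindent\emph{The Taylor remainder.} For the old mutations, let $\Delta=q(t+1)-q$. By \eqref{slow}, we have $|\Delta_v|\prec(\sqrt\delta+n^{-1/2})(q_v+1/\theta)$. Using \eqref{derivs} and $\|\Delta\|_P^2\prec S$, we see that these mutations contribute
\begin{equation}\label{taylor}
\sum_v\varphi'(q_v)\Delta_v+\frac12\sum_v\varphi''(q_v)\Delta_v^2+\Op\big(\theta S(\sqrt\delta+n^{-1/2})\big).
\end{equation}

\medskip\noindent\emph{The first-order term.} Apply part 2 of Lemma \ref{LD} with $c=\varphi'/\theta$. By \eqref{dq}, the first sum in \eqref{taylor} is $\theta N^{-1}\sum_i(\rho(\zeta_i)+e_i')y_i'$. By the Cauchy--Schwarz inequality, the terms $e_i'$ contribute $\Op(\theta\delta S\sqrt n)$.

We have $y_i'\prec S\sqrt{nN}$ and $E[(y_i')^2]\prec S^2n$. By Bernstein's inequality, the average of the $\rho(\zeta_i)y_i'$ is within $\Op(S\sqrt{n/N})$ of its mean. By \eqref{EY}, this mean is $\sum_vc(q_v)b_v+\Op(\delta S\sqrt n)$. To evaluate the sum, use the identity
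\[
(x_{av}-x_{a'v})^2=2q_v(1-q_v)+(1-2q_v)(x_{av}+x_{a'v}-2q_v)-2(x_{av}-q_v)(x_{a'v}-q_v).
\]
Multiply by $c(q_v)$ and sum over $v$. By part 2 of Lemma \ref{LD}, applied to $c(p)(1-2p)$, the middle term has mean square $\Op(S^2n)$. For the last term, we fix $a'$ and apply part 1 of Lemma \ref{LD}, and then average over $a'$. This bounds its mean square by a logarithmic factor times
\[
S\sum_vc(q_v)^2P_v\,q_v(1-q_v)\prec S^2N/\theta^2\le S^2n.
\]
Using the bounds on $\psi$ from Lemma \ref{onestep}, we conclude that
\begin{equation}\label{first}
\sum_v\varphi'(q_v)\Delta_v=\alpha\sum_v\varphi'(q_v)q_v(1-q_v)+\Op(\theta\delta S\sqrt n+\delta S\alpha N).
\end{equation}

\medskip\noindent\emph{The second-order term.} Let $\langle y,y'\rangle=\sum_v\varphi''(q_v)y_vy_v'$, so that $|\langle y,y'\rangle|\lesssim\theta\|y\|_P\|y'\|_P$. Let $Y_i^\circ=Y_i-E[Y_i]$ and $\xi=N^{-1}\sum_iY_i^\circ$. By Lemma \ref{onestep} and part 1 of Lemma \ref{LD},
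\[
\Delta=\xi+b+r,\qquad\|r\|_P\prec\delta\sqrt S.
\]
Since $|b_v|\prec q_v(1-q_v)/\sigma$, we have $\|b\|_P\prec1$ and $\sum_v|\varphi''(q_v)|b_v^2\prec SN/\sigma^2$. It follows that $\|\xi\|_P$ and $\|E[Y_1]\|_P$ are $\Op(\sqrt S)$. By the Cauchy--Schwarz inequality,
\[
\langle\Delta,\Delta\rangle=\langle\xi,\xi\rangle+\Op(\theta\delta S\sqrt n+\delta S\alpha N).
\]

We next bound the off-diagonal part of $\langle\xi,\xi\rangle$. Let $A_j=\sum_{i<j}Y_i^\circ$. The partial sums of $\sum_j\langle Y_j^\circ,A_j\rangle$ form a martingale. Part 1 of Lemma \ref{LD} gives $\|A_j\|_P\prec N\sqrt S$ and $\|Y_j^\circ\|_P\prec\sqrt{SN}$. It also gives, for every vector $y$,
\[
E\Big[\Big(\sum_vy_v(X_{1v}-q_v)\Big)^2\Big]\lesssim\frac1N\sum_i\Big(\sum_vy_v(x_{iv}-q_v)\Big)^2+\sum_vp_vy_v^2\prec S\sum_vP_vy_v^2.
\]
Stop the martingale if $\|A_j\|_P$ exceeds its bound. Then its increments are $\Op(\theta SN^{3/2})$, and their conditional variances are $\Op(\theta^2S^2N^2)$. By Freedman's inequality, the martingale is $\Op(\theta SN^{3/2})$. Replacing $Y_i^\circ$ by $Y_i$ in the diagonal part costs only $\Op(\theta S/N)$, so
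\[
\langle\xi,\xi\rangle=\frac1{N^2}\sum_i\rho(\zeta_i)^2\sum_v\varphi''(q_v)(X_{iv}-q_v)^2+\Op(\theta S/\sqrt N).
\]

Now $(X_{iv}-q_v)^2=q_v(1-q_v)+(1-2q_v)(X_{iv}-q_v)$. By Lemma \ref{shape}, the average of the $\rho(\zeta_i)^2$ is $\beta+\Op(\delta)$. By part 2 of Lemma \ref{LD} with $c(p)=\varphi''(p)(1-2p)/\theta^2$, the terms that are linear in $X_{iv}-q_v$ contribute $\Op(\theta^2S\sqrt n/N)=\Op(\theta Sn^{-1/2})$. Therefore,
\begin{equation}\label{second}
\frac12\langle\Delta,\Delta\rangle=\chi\sum_v\varphi''(q_v)q_v(1-q_v)+\Op\big(\theta S(\delta\sqrt n+n^{-1/2})+\delta S\alpha N\big).
\end{equation}

\medskip\noindent\emph{Conclusion.} Together, \eqref{new}, \eqref{taylor}, \eqref{first} and \eqref{second} give the formula in part 3, with error
\[
\Op\big(\theta S(\delta\sqrt n+\sqrt\delta+n^{-1/2})+\delta S\alpha N\big).
\]
Considering the cases $n\le\sigma$ and $n>\sigma$ separately gives $\theta\sqrt n\lesssim\sqrt\sigma\,(\theta+\alpha N)$. By \eqref{sigmarange}, both $\delta\sqrt\sigma$ and $\sqrt\delta$ are $O(\sigma^{-1/2}+N^{-c_1/2})$. The error is thus $\Op(\mathcal E(t,\theta))$, which completes the proof.
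\end{proof}

\end{document}
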